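\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\fS}{\mathfrak S}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\cH}{\mathscr H}
\newcommand{\cG}{\mathscr G}
\newcommand{\cE}{\mathcal E}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ri}{{\rm i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Square-integrability in quantum higher Teichm\"uller theory]
{Square-integrability of the mapping class group representations of quantum higher Teichm\"uller theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

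\keywords{quantum higher Teichm\"uller theory, quantum cluster varieties, mapping class groups, McShane identities}

\begin{abstract}
The quantum coordinate changes for the moduli space of ${\rm PGL}_n$-local systems on a punctured surface give projective unitary representations of the mapping class group. They were constructed by Kashaev and by Chekhov and Fock for $n=2$, and by Fock, Goncharov and Shen for all $n$. We show that all of them are square-integrable: for every $n\ge2$, every Planck constant and every central character, the representation is contained in a multiple of the twisted regular representation. Hence it is tempered, and it has no irreducible subrepresentation when the group is infinite. In genus at least two it is a factor representation of type ${\rm II}_1$, determined by its cocycle and by one number. The proof rests on an operator inequality of McShane type, which we derive from the naturality of the Goncharov--Shen potentials as closed quadratic forms.
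\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $\fS$ be a connected {\em punctured surface} that admits an ideal triangulation, and let $\Gamma$ be its pure mapping class group. For $n\ge 2$, Fock and Goncharov \cite{FG06} attach to each triangulation $\lambda$ a coordinate system on the moduli space $\mathscr X_{{\rm PGL}_n,\fS}$ of framed local systems. The points with positive coordinates form the {\em higher Teichm\"uller space}. To quantize it, one replaces each chart by a quantum torus algebra, and each change of charts by an isomorphism $\Phi^q_{\lambda\lambda'}$ composed of quantum mutations \cite{FG09a}. The same isomorphisms govern skein theory. Indeed, Kim and Wang \cite{KW24} proved that an $n$-th root version of $\Phi^q_{\lambda\lambda'}$ relates the ${\rm SL}_n$-quantum traces of L\^e and Yu \cite{LY23} for $\lambda$ and $\lambda'$.

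When $q=e^{\pi\ri\hbar}$ with $\hbar>0$, the quantum coordinates can be realized as positive operators on a Hilbert space $\cH_\chi$. Here the real {\em central character} $\chi$ records the eigenvalues of the monodromies around the punctures. The coordinate changes are then implemented by unitary operators, and one obtains a projective unitary representation
$$
U:\Gamma\to {\rm U}(\cH_\chi),\qquad U_\varphi U_\psi=\kappa(\varphi,\psi)\,U_{\varphi\psi},\qquad |\kappa|=1 .
$$
This is due to Kashaev \cite{Kas98} and to Chekhov and Fock \cite{CF99} for $n=2$, and to Fock and Goncharov \cite{FG09b} and Goncharov and Shen \cite{GS19} in general. These representations are the principal output of quantum higher Teichm\"uller theory.

Much is known about individual operators and about cutting. For $n=2$, Kashaev \cite{Kas01} diagonalized the Dehn twists, Teschner \cite{Tes07} decomposed $\cH_\chi$ along a pants decomposition, and the phases were studied in \cite{FK14,Kim21}. For higher $n$, the spectral theory relevant to Dehn twists was developed by Schrader and Shapiro \cite{SS18}. The representation as a whole is much less understood. To our knowledge it was not known whether it is irreducible, or whether it is tempered.

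The classical theory suggests an answer. The group $\Gamma$ acts properly on higher Teichm\"uller space \cite{FG06,Lab08}, and the quantum counterpart of a proper action is a representation with square-summable matrix coefficients. For $n=2$ this is also what one expects from Verlinde's proposal \cite{Ver90} to realize $\cH_\chi$ by square-integrable conformal blocks. We prove it for all $n$. Write $\ell^2(\Gamma,\kappa)$ for the {\em twisted regular representation}, in which $\varphi$ sends the basis vector $\delta_\psi$ to $\kappa(\varphi,\psi)\delta_{\varphi\psi}$.

\begin{theorem}[main theorem]\label{thm.main}
Let $n\ge2$ and $\hbar>0$, and let $\chi$ be any central character.
\begin{enumerate}[label={\rm(\arabic*)}]
\item (Theorem \ref{thm.l2}) For all $f,g$ in a dense subspace of $\cH_\chi$,
$$
\sum_{\varphi\in\Gamma}|\la f,U_\varphi g\ra|^2<\infty .
$$
\item (\S\ref{subsec.structure}) $\cH_\chi$ is a subrepresentation of $\ell^2(\Gamma,\kappa)^{\oplus\infty}$. In particular it is tempered, its matrix coefficients vanish at infinity, and every mapping class of infinite order acts with purely absolutely continuous spectrum.
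\item (\S\ref{subsec.structure}) If $\Gamma$ is infinite, then $\cH_\chi$ has no irreducible subrepresentation.
\item (\S\ref{subsec.structure}) Suppose that $\fS$ has genus at least two. Then the $U_\varphi$ generate a factor of type ${\rm II}_1$, and $\cH_\chi$ is determined up to unitary equivalence by $\kappa$ and by its von Neumann dimension, a number in $(0,\infty]$. Moreover
$$
\cH_\chi\otimes\overline{\cH_\chi}\;\cong\;\ell^2(\Gamma)^{\oplus\infty}.
$$
\end{enumerate}
\end{theorem}

Parts (1)--(3) are proved also for surfaces with boundary. The genuine representations $\cH_\chi\otimes\overline{\cH_\chi}$ in (4) are the fibers of the representation that Fock and Goncharov \cite{FG09b} attach to the symplectic double. By (4), their equivalence class does not depend on $n$, $\hbar$ or $\chi$.

\subsection{Main ideas}

The operator $U_\varphi$ is a long product of quantum dilogarithms, and we never estimate its kernel. We use positivity instead.

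Consider first a hyperbolic surface and a horocycle of length $W$ around a cusp. Every simple ideal arc leaving the cusp is followed on the horocycle by a gap, and the lengths of the gaps add up to at most $W$. This is the easy half of McShane's identity \cite{McS98}. It can be proved by flips, because a flip splits one corner of a triangulation into two; see Bowditch \cite{Bow96}. In higher rank the role of $W$ is played by the potentials of Goncharov and Shen \cite{GS15}. They were used for classical McShane identities by Huang and Sun \cite{HS23}; see also \cite{GSun24}.

Our first step is to show that this argument survives quantization. A quantum potential is a sum of Weyl-ordered monomials, each of which is a positive operator. We prove that its naturality under a flip holds as an equality of closed quadratic forms (Lemma \ref{lem.P4}). As in \cite{KW24}, we cut the surface so that only the quadrilateral has to be examined. Equalities of forms can be combined with the fact that inversion reverses the order of positive operators. The result is a quantum McShane inequality (Proposition \ref{prop.mcshane}).

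The second step is to iterate this inequality along a system of arcs that cuts $\fS$ into a disc. Such a system has trivial stabilizer, so the iterated sum bounds a sum over $\Gamma$ (Proposition \ref{prop.bessel}). This settles the case of surfaces with boundary.

Without boundary a third step is needed, because the potential at a puncture does not commute with the central elements. It acts only on a direct integral of the $\cH_\chi$ along a line of central characters. The McShane inequality then gives exponential decay of the Fourier transforms of the matrix coefficients in one direction. Replacing $\varphi$ by $\varphi^{-1}$ gives decay in the other direction, and we obtain a bound at every point of the line (\S\ref{subsec.closed}).

We do not compute the von Neumann dimension. For $n=2$ it would be interesting to compare it with the quantum volumes of \cite{CEMR24}.

\section{Quantum coordinate change operators}

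This section recalls the construction of the representations, following \cite{FG09b,GS19}. We fix $n\ge2$ and $\hbar>0$. Inner products are linear in the first variable.

\subsection{Surfaces and quivers}

A {\bf pb surface} $\fS$ is a compact connected oriented surface with finitely many punctures removed, at least one on each boundary circle. The disc with $k$ punctures on its boundary is the polygon $\bP_k$. We assume that $\fS$ has an ideal triangulation. Triangulations include the boundary arcs, and they may have self-folded triangles. An edge can be {\bf flipped} if it is a side of two different triangles. Any two triangulations containing a given set of arcs are connected by flips at other edges \cite{Hat91}. The group $\Gamma$ consists of the orientation-preserving mapping classes that fix each puncture and each boundary arc.

Subdivide each triangle of a triangulation $\lambda$ into $n^2$ small triangles. Its {\bf vertices} are the points with integer barycentric coordinates $(i,j,k)$, $i+j+k=n$, other than the three corners. Each small edge between two vertices is an arrow, directed like the parallel side of the counterclockwise boundary. It has weight $\frac12$ if it lies on a side and weight $1$ otherwise. Gluing the triangles gives a quiver with vertex set $V_\lambda$ and signed adjacency matrix $Q_\lambda$. Put
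$$
\Lambda_\lambda=\bigoplus_{v\in V_\lambda}\bR e_v,\qquad \la e_v,e_w\ra=Q_\lambda(v,w).
$$
If we cut $\fS$ along some edges, every vertex on them acquires two copies. Sending $e_v$ to the sum of its copies embeds $\Lambda_\lambda$ into the space of the cut surface, and preserves the form.

For $1\le i\le n-1$, the vertices of a triangle at distance $i$ from a corner lie on a line parallel to the opposite side. The lines of consecutive corners at a puncture join up to form the {\bf path of level $i$} around it. We direct this path clockwise, that is, against its arrows.

\subsection{Weyl systems and mutations}

Let $\Lambda$ be a finite-dimensional real vector space with a skew form. A {\bf Weyl system} on $\Lambda$ is a family of self-adjoint operators $x(b)$, $b\in\Lambda$, on a Hilbert space, such that $x(tb)=tx(b)$ for $t\in\bR$, the map $b\mapsto e^{\ri x(b)}$ is strongly continuous, and
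$$
e^{\ri x(b)}e^{\ri x(b')}=e^{-\pi\ri\hbar\la b,b'\ra}e^{\ri x(b+b')}.
$$
Thus $[x(b),x(b')]=2\pi\ri\hbar\la b,b'\ra$. For $\Lambda=\Lambda_\lambda$, the positive operators $e^{x(b)}$ represent the Weyl-ordered monomials of the quantum torus.

By the Stone--von Neumann theorem, an irreducible Weyl system is determined by its {\bf central character}, the linear form by which the radical of $\Lambda$ acts. It can be realized on some $L^2(\bR^d)$ by operators that are affine in the coordinates and the derivatives. We let $\cG$ be the span of the functions $e^{-|s|^2+l(s)}$, with $l$ a complex-valued linear form. This dense subspace lies in the domain of every $e^{x(b)}$ and is preserved by it.

Let $\Phi=\Phi^\hbar$ be Faddeev's quantum dilogarithm, normalized as in \cite{FG09b}. It is holomorphic and nowhere zero for $|{\rm Im}\,z|<\pi(1+\hbar)$, and $|\Phi|=1$ on $\bR$. It tends to $1$ as ${\rm Re}\,z\to-\infty$, uniformly for $|{\rm Im}\,z|\le\pi\hbar$. Finally,
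\begin{equation}\label{eq.Phi}
\Phi(z+\pi\ri\hbar)=(1+e^z)\,\Phi(z-\pi\ri\hbar),\qquad
\Phi(z)\Phi(-z)={\rm const}\cdot e^{z^2/4\pi\ri\hbar}.
\end{equation}

The mutation of a quiver at a vertex $k$ comes with the form-preserving linear map
$$
\mu_k:\quad e'_k\mapsto -e_k,\qquad e'_v\mapsto e_v+\max\{Q(v,k),0\}\,e_k\quad(v\ne k).
$$
The {\bf mutation} of a Weyl system $x$ is the Weyl system
\begin{equation}\label{eq.mut}
x'(b)=\Phi(x(e_k))\;x(\mu_k b)\;\Phi(x(e_k))^{-1}
\end{equation}
on the same Hilbert space. Mutating twice at $k$ gives back $x$. The formula also makes sense if $x$ is defined only on a subspace containing $e_k$.

\subsection{Flips and the representation of $\Gamma$}\label{subsec.flip}

Identify $\bP_4$ with the square $[0,n]^2$, triangulated by the diagonal through $(0,0)$. Its vertices are the integer points $(s,t)$ other than the corners. Write $\sigma=s+t$ and $\delta=t-s$. The flip is realized by mutations in $n-1$ {\bf stages} $l=0,\dots,n-2$. In stage $l$ we mutate, in any order, at the vertices with
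\begin{equation}\label{eq.stage}
|\delta|\le l,\qquad \delta\equiv l \pmod 2,\qquad |\sigma-n|\le n-2-l .
\end{equation}
These mutations form the octahedron recurrence \cite[\S10]{FG06}. At the moment when $k=(s,t)$ is mutated, it has exactly four arrows:
\begin{equation}\label{eq.four}
(s,t\pm1)\longrightarrow k\longrightarrow(s\pm1,t).
\end{equation}
The reverse flip consists of the same mutations in the opposite order. We call the $e_v$ for $v$ in the interior of $\bP_4$ the {\bf interior vectors}. Their span is not changed by the maps $\mu_k$.

For a flip $\lambda\leadsto\lambda'$ on a general surface, cut along all the other edges and perform these mutations in the resulting copy of $\bP_4$. The maps $\mu_k$ only add interior vectors, so their composite carries $\Lambda_{\lambda'}$ to $\Lambda_\lambda$. Thus \eqref{eq.mut} turns a Weyl system on $\Lambda_\lambda$ into one on $\Lambda_{\lambda'}$. In the absence of self-folded triangles this is the operator version of $\Phi^q_{\lambda\lambda'}$; see \cite[\S3.5]{KW24}. We call a vector of the cut space {\bf inert} if it is orthogonal to the interior vectors. The dilogarithms commute with the operators of inert vectors.

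\begin{theorem}[\cite{FG06,FG09b,KN11,GS19}]\label{thm.consistency}
The Weyl system obtained by a sequence of flips from $\lambda$ to $\lambda'$ does not depend on the sequence.
\end{theorem}

We need to recall that this is a local statement. Two sequences differ by the relations for a flip and its reverse, for flips in quadrilaterals with no common triangle, and for the pentagon \cite[Theorem 3.10]{FST08}. After cutting, each is a relation in one or two polygons, where it is a trivial cluster transformation. By \cite{KN11}, the operator relation then splits into an identity of linear maps and an identity among dilogarithms of vectors interior to the polygons. So it holds whether or not sides are glued, and it is unaffected by adjoining vectors orthogonal to these interior vectors.

Now fix an irreducible Weyl system on some $\Lambda_{\lambda_0}$, with central character $\chi$, on a Hilbert space $\cH_\chi$. By Theorem \ref{thm.consistency} it determines an irreducible system $x_\lambda$ on $\cH_\chi$ for every $\lambda$. The flips identify the radicals of all the $\Lambda_\lambda$ with one space $Z$. It is spanned by the logarithms of the monodromy invariants of the punctures and boundary circles, and $\Gamma$ acts trivially on it \cite{GS19}. Hence for $\varphi\in\Gamma$ there is a unitary $U_\varphi$, unique up to a phase, with
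\begin{equation}\label{eq.U}
U_\varphi\,x_\lambda(e_v)\,U_\varphi^{-1}=x_{\varphi\lambda}(e_{\varphi v})
\end{equation}
for one, and therefore for every, $\lambda$. This is the representation we study.

\section{Naturality of potentials as quadratic forms}

For a Weyl system $x$ and a vector $b$, define the closed quadratic form
$$
\fq_b(f)=\|e^{x(b)/2}f\|^2\in[0,\infty],
$$
with the value $\infty$ outside the domain of $e^{x(b)/2}$. Equalities and inequalities of forms are meant for all vectors $f$. In this section we exhibit sums of such forms that do not change under flips.

\subsection{A single mutation}

The next lemma is a version for quadratic forms of the familiar expression of a sum of two $q$-commuting positive operators through the quantum dilogarithm; compare \cite{Wor00}.

\begin{lemma}\label{lem.sum}
Let $x'$ be the mutation of $x$ at $k$, and identify the two vector spaces by $\mu_k$. Then
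$$
\begin{array}{ll}
\fq'_b=\fq_b&\text{if }\la e_k,b\ra=0,\\[2pt]
\fq'_b=\fq_b+\fq_{b+e_k}&\text{if }\la e_k,b\ra=1,\\[2pt]
\fq_b=\fq'_b+\fq'_{b+e_k}&\text{if }\la e_k,b\ra=-1.
\end{array}
$$
\end{lemma}

\begin{proof}
The first case is clear. In the second, we may realize the Hilbert space as vector-valued $L^2(\bR)$, with $x(e_k)=s$ and $x(b)=-2\pi\ri\hbar\,\partial_s$. Then $x(b+e_k)=G^{-1}x(b)G$, where $G(s)=e^{\ri s^2/4\pi\hbar}$.

By the Paley--Wiener theorem, the domain of $e^{x(b)/2}$ is the Hardy space of the strip $-\pi\hbar<{\rm Im}\,z<0$. It consists of the functions that extend holomorphically to the strip with bounded $L^2$-norms on horizontal lines, and on it $(e^{x(b)/2}f)(s)=f(s-\pi\ri\hbar)$.

The behavior of $\Phi$ at $-\infty$ and the second equation of \eqref{eq.Phi} show that $|\Phi|^{-1}$ and $1+|G|$ are bounded by constant multiples of each other on the closed strip. So $\Phi^{-1}f$ is in the Hardy space if and only if $f$ and $Gf$ are. Since $\overline{\Phi(z)}=\Phi(\bar z)^{-1}$, the first equation of \eqref{eq.Phi} gives
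$$
|\Phi(s-\pi\ri\hbar)|^{-2}=1+e^s=1+|G(s-\pi\ri\hbar)|^2 .
$$
Multiplying by $|f(s-\pi\ri\hbar)|^2$ and integrating yields $\fq_b(\Phi^{-1}f)=\fq_b(f)+\fq_{b+e_k}(f)$, as required.

In the third case we use the strip $0<{\rm Im}\,z<\pi\hbar$, with $\Phi$ and $G^{-1}$ in place of $\Phi^{-1}$ and $G$. We get $\fq_b(\Phi f)=\fq_b(f)+\fq_{b+e_k}(f)$, and it remains to replace $f$ by $\Phi^{-1}f$.
\end{proof}

\subsection{The quadrilateral}

Fix a corner of $\bP_4$ and a level $i$. For either triangulation, let $v_0,\dots,v_{r+1}$ be the path of level $i$ around this corner. It runs from one side to another. Put
$$
p_j=e_{v_0}+\dots+e_{v_j}\quad(0\le j\le r),\qquad z=e_{v_0}+\dots+e_{v_{r+1}} .
$$
We call the $p_j$ the {\bf terms} of the path and $z$ its {\bf total}, and use the same words for a path crossing a single triangle.

The sum $\sum_je^{x(p_j)}$ is a Goncharov--Shen potential. Up to a monomial factor, it is the sum over network paths that computes the quantum trace of a corner arc with adjacent states \cite[\S4.2]{KW24}. Its invariance as a Laurent polynomial is known \cite{SS17,GS19}. We need the following stronger statement.

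\begin{lemma}\label{lem.P4}
The total $z$ is inert, and the linear map of the flip identifies the totals for the two triangulations. If $y$ is inert, then the form $\sum_j\fq_{y+p_j}$ is the same before and after the flip.
\end{lemma}

Here the Weyl system need only be defined on the span of $y+e_{v_0}$ and the interior vectors.

\begin{proof}
By rotating the square, and reversing the flip if necessary, we may assume that the corner is $(0,0)$. We define a path at every intermediate step. Give $(s,t)$ the initial level $\max\{s,t\}$, and raise its level by $1$ each time it is mutated. By \eqref{eq.stage}, its level at the start of stage $l$ is
\begin{equation}\label{eq.level}
\min\Big\{\sigma,\ n,\ \Big\lceil\tfrac12\big(\sigma+\max\{|\delta|,l\}\big)\Big\rceil\Big\},
\end{equation}
and its final level is $\min\{\sigma,n\}$.

Along each line $\delta={\rm const}$, this function increases strictly with $\sigma$ until it reaches $n$. The same holds in the course of a stage if we mutate in order of decreasing $\sigma$, as we may. So at every step the vertices of level $i$ have distinct values of $\delta$. List them by decreasing $\delta$, and define terms and a total as above. At the first and last steps this list is the path of level $i$.

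Consider the mutation at $k=(s,t)$ in stage $l$. By \eqref{eq.stage} and \eqref{eq.level}, the vertices $k$, $(s-1,t)$ and $(s,t-1)$ have level $i_0=\frac12(\sigma+l)$, while $(s,t+1)$ and $(s+1,t)$ have level $i_0+1$. By \eqref{eq.four} there are three cases.

If $i\ne i_0,i_0+1$, then $k$ is not adjacent to the list, and nothing changes.

If $i=i_0$, then $k=v_j$ for some $j$, and $v_{j+1}\to k\to v_{j-1}$. So $\la e_k,\cdot\ra$ equals $1$ on $p_{j-1}$ and $p_j=p_{j-1}+e_k$, and it vanishes on the other terms and on $z$. The new list omits $k$, and $\mu_k$ adds $e_k$ to $e_{v_{j+1}}$. Hence the total is unchanged, and the new terms are the old ones with $p_j$ deleted. The second case of Lemma \ref{lem.sum} applies to $b=y+p_{j-1}$.

If $i=i_0+1$, then $(s,t+1)$ and $(s+1,t)$ are consecutive entries $v_j,v_{j+1}$, since $k$ is about to take the only value of $\delta$ between theirs. Now $v_j\to k\to v_{j+1}$. So $\la e_k,\cdot\ra$ equals $-1$ on $p_j$, and it vanishes on the other terms and on $z$. The new list has $k$ inserted, and $\mu_k$ adds $e_k$ to $e_{v_j}$ and negates $e_k$. Hence the total is unchanged, and the new terms are the old ones together with $p_j+e_k$. The third case of Lemma \ref{lem.sum} applies to $b=y+p_j$.

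So the form is preserved at each step. Moreover $z$ is orthogonal to all the vectors at which we mutate. These span the interior vectors, because every interior vertex is mutated at least once.
\end{proof}

\subsection{Corner vectors}\label{subsec.corner}

Fix a puncture $m$ of $\fS$, lying on the boundary if $\partial\fS\ne\emptyset$. Choose a complete hyperbolic metric in which the punctures are cusps and the boundary is geodesic, and represent ideal arcs by geodesics. The simple oriented ideal arcs leaving $m$ meet a small horocycle at $m$ in distinct initial points.

If $m$ is on the boundary, let $\cE$ be the set of these points. If it is not, let $\cE$ be their preimage in the universal cover of the horocycle, and let $\tau$ be the clockwise deck transformation. In both cases $\cE$ is linearly ordered in the clockwise direction. We call its elements {\bf ends}. Mapping classes act on $\cE$ preserving the order. When $\partial\fS=\emptyset$, this action depends on a choice of lift, and the lifts commute with $\tau$.

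Let $\cE_\lambda\subset\cE$ consist of the ends of the edges of $\lambda$. For $\ep\in\cE_\lambda$, let $u_\ep$ be the vertex at distance $1$ from $m$ along $\ep$. Unless $\ep$ is the last end, it has a successor $\ep^+\in\cE_\lambda$, and the two bound a corner of a triangle. Let $w_\ep$ be the vertex $(n-2,1,1)$ of that triangle, where the corner is $(n,0,0)$. We attach to these ends {\bf corner vectors} $a_\ep$ satisfying
\begin{equation}\label{eq.a}
a_{\ep^+}=a_\ep+e_{u_{\ep^+}} .
\end{equation}

If $\partial\fS\neq\emptyset$, we put $a_\ep=e_{u_\ep}$ for the first end, and set $\wt\Lambda_\lambda=\Lambda_\lambda$.

If $\partial\fS=\emptyset$, let $\wt\Lambda_\lambda$ be the space generated by $\Lambda_\lambda$ and the $a_\ep$, subject to \eqref{eq.a}. It has one more dimension than $\Lambda_\lambda$. We extend the form by
\begin{equation}\label{eq.rhombus}
\la e_v,a_\ep\ra=\delta_{v,u_\ep}+\delta_{v,u_{\ep^+}}-\delta_{v,w_\ep}.
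\end{equation}
This is compatible with \eqref{eq.a}, because the arrows at $u_{\ep^+}$ are
$$
u_{\ep^{++}}\to u_{\ep^+}\to u_\ep,\qquad w_\ep\to u_{\ep^+}\to w_{\ep^+}.
$$
For a flip, choose an end $\ep$ that survives it. We regard $a_\ep$ as the basis vector of an extra vertex $*$, joined by \eqref{eq.rhombus} to three vertices of its triangle in the cut surface, and perform the usual mutations.

\begin{lemma}\label{lem.corner}
Flips transport Weyl systems on the spaces $\wt\Lambda_\lambda$, independently of the choice of $\ep$, and Theorem \ref{thm.consistency} holds for them. If $\alpha<\beta$ are ends common to $\lambda$ and a flip of $\lambda$, then the form
$$
\fw_\lambda[\alpha,\beta)=\sum_{\ep\in\cE_\lambda,\ \alpha\le\ep<\beta}\fq_{a_\ep}
$$
is not changed by the flip.
\end{lemma}

\begin{proof}
Suppose first that $\partial\fS=\emptyset$. We check that the mutations preserve the rule \eqref{eq.rhombus} for the arrows at $*$. This is clear if the corner is outside the quadrilateral. Otherwise we may again assume that the corner is at $(0,0)$. Then $u_\ep,u_{\ep^+},w_\ep$ are $(0,1),(1,1),(1,2)$. In stage $0$, the mutation at $(1,1)$ replaces this triple by $(0,1),(1,0),(1,1)$, which is the triple for the new triangulation. None of these three vertices is mutated later.

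Now let $\fS$ be arbitrary. For a surviving end $\ep$, let $\bar e_\ep$ be the vector of the copy of $u_\ep$, in the cut surface, that belongs to the corner following $\ep$. Put $y_\ep=a_\ep-\bar e_\ep$. If $\ep<\ep'$ are consecutive surviving ends, then \eqref{eq.a} gives $y_{\ep'}=y_\ep+z$. Here $z$ is the total of the path of level $1$ across the triangle or quadrilateral between them.

One of the $y_\ep$ is inert and preserved by the linear map of the flip. Indeed, in the presence of boundary the first one is $0$. Without boundary, $*$ has the same arrows to the interior vertices as the copy of $u_\ep$. By Lemma \ref{lem.P4}, all the $y_\ep$ are therefore inert and preserved. This proves independence of $\ep$.

The same argument applies to the polygons in the relations of Theorem \ref{thm.consistency}, if we use an end that survives the whole relation. So that theorem extends to $\wt\Lambda_\lambda$.

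Finally, the corner vectors between consecutive surviving ends are the vectors $y_\ep+p_j$. The last assertion thus follows from Lemma \ref{lem.P4}.
\end{proof}

From now on we fix a Weyl system on one of the spaces $\wt\Lambda_\lambda$, and transport it to all of them.

\subsection{The operator of a chain}

\begin{definition}
A {\bf chain} of length $j\ge0$ is a sequence $c=(\ep_1,\dots,\ep_j)$ of ends of distinct, pairwise disjoint, non-boundary arcs $\gamma_1,\dots,\gamma_j$, such that
$$
\ep_i<\ep_{i+1}<\eta_i\qquad(1\le i<j).
$$
Here $\eta_i$ is the first end after $\ep_i$ that belongs to one of $\gamma_1,\dots,\gamma_i$ or to a boundary arc.
\end{definition}

Let $c$ be a chain of length $j\ge1$, write $\ep=\ep_j$, and let $\lambda$ contain the arcs of $c$. We define two potentials, one at each endpoint of $\gamma_j$. The first is
$$
\fw_c^+=\fw_\lambda[\ep_j,\eta_j).
$$
For the second, note that $u_\ep$ also lies on the path of level $n-1$ around the other endpoint of $\gamma_j$. That path arrives at $u_\ep$ through the triangle of the corner following $\ep$. Follow it backwards from $u_\ep$, through vertices $o_1,o_2,\dots$, up to the first vertex $o_{r+1}$ that lies on an arc of $c$ or on the boundary. Put
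$$
\fw_c^-=\sum_{i=0}^{r}\fq_{b_i},\qquad b_i=-a_\ep-e_{o_1}-\dots-e_{o_i}.
$$

\begin{lemma}\label{lem.chain}
The forms $\fw_c^+$ and $\fw_c^-$ do not depend on $\lambda$.
\end{lemma}

\begin{proof}
It suffices to consider a flip at an edge that is not an arc of $c$. For $\fw_c^+$ we apply Lemma \ref{lem.corner}.

For $\fw_c^-$, cut along all the other edges. The path breaks into consecutive passages through triangles and through the quadrilateral. Let $z_1,z_2,\dots$ be their totals, starting from $u_\ep$. The vectors $b_i$ belonging to the $l$-th passage are
$$
-y_\ep-z_1-\dots-z_l+p,
$$
where $p$ runs over the terms of that passage. The vector $-y_\ep-z_1-\dots-z_l$ is inert and preserved by the flip. So Lemma \ref{lem.P4} applies to each passage through the quadrilateral, and the other passages are unaffected.
\end{proof}

The form $\fr_c=\fw_c^++\fw_c^-$ is closed and densely defined. Let $R_c$ be its positive self-adjoint operator. Since $\fr_c\ge\fq_{a_\ep}+\fq_{-a_\ep}$, we have $R_c\ge2$. In particular $R_c^{-1}$ is bounded. For every $\lambda$ containing the arcs of $c$, the inequality $\fr_c\ge\fq_{-a_\ep}$ gives
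\begin{equation}\label{eq.gap}
\begin{aligned}
\la R_c^{-1}f,f\ra&=\sup_g\big(2\,{\rm Re}\la f,g\ra-\fr_c(g)\big)\\
&\le\sup_g\big(2\,{\rm Re}\la f,g\ra-\fq_{-a_\ep}(g)\big)=\fq_{a_\ep}(f).
\end{aligned}
\end{equation}
The right-hand side depends on $\lambda$, but the left-hand side does not. So $R_c^{-1}$ plays the role of the gap of $\gamma_j$: it fits inside every corner that follows $\ep$.

\section{Square-integrability of the representations}

We first prove the quantum McShane inequality and iterate it. We then deduce the main estimate, treating surfaces with and without boundary separately, and complete the proof of Theorem \ref{thm.main}.

\subsection{A quantum McShane inequality}

\begin{proposition}\label{prop.mcshane}
Let $c$ be a chain, possibly empty, let $\lambda$ contain its arcs, and let $\alpha<\beta$ be in $\cE_\lambda$. Then for every vector $f$,
$$
\sum_\ep\la R_{(c,\ep)}^{-1}f,f\ra\le\fw_\lambda[\alpha,\beta)(f),
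$$
where the sum is over all $\ep\in\cE$ such that $\alpha\le\ep<\beta$ and $(c,\ep)$ is a chain.
\end{proposition}

\begin{proof}
We use the combing procedure of Mosher \cite{Mos88}. It suffices to treat a single corner, $\beta=\alpha^+$, and a finite set $F$ of ends in the sum. Let $e$ be the side opposite to this corner. If $\ep\in F\setminus\{\alpha\}$, then its arc $\gamma$ crosses $e$ first. Let $N(\ep)$ be the number of intersections of $\gamma$ with the edges of $\lambda$ other than $e$. We argue by induction on $\sum_{\ep\in F\setminus\{\alpha\}}(1+N(\ep))$.

If $F\subset\{\alpha\}$, the assertion is \eqref{eq.gap}.

Otherwise some such $\gamma$ crosses $e$, so $e$ is neither a boundary edge nor an arc of $c$. Nor is $e$ the inner edge of a self-folded triangle. If it were, then $\gamma$ would re-enter that triangle between $e$ and its own initial segment, and being simple it would spiral forever around the enclosed puncture. So we may flip $e$, obtaining a triangulation $\lambda'$ with a new edge $e'$. An end $\alpha'$ of $e'$ divides our corner in two, and Lemma \ref{lem.corner} gives
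$$
\fw_\lambda[\alpha,\beta)=\fw_{\lambda'}[\alpha,\alpha')+\fw_{\lambda'}[\alpha',\beta).
$$

It remains to see that $N(\ep)$ drops for each $\ep\in F\setminus\{\alpha,\alpha'\}$. After crossing $e$, the arc $\gamma$ leaves the quadrilateral through a side $e''\neq e$, which is the first edge of $\lambda'$ that it crosses. The edge $e'$ is homotopic to the initial part of $\gamma$ up to that point, followed by a part of $e''$. Pushing the first part off $\gamma$, we see that $\gamma$ meets $e'$ fewer times than it meets $e''$. The new value of $N(\ep)$ counts $e'$ in place of $e''$, so it is smaller. The induction hypothesis now applies to both new corners.
\end{proof}

For a chain $c$ of length $N$, let $c|j$ be its initial part of length $j$, and put
$$
D_c=R_{c|N}\cdots R_{c|2}R_{c|1}.
$$

\begin{proposition}\label{prop.bessel}
Let $\alpha<\beta$ be in $\cE_\lambda$. Let $\mathcal C$ be a set of chains of length $N\ge1$ whose first ends lie in $[\alpha,\beta)$. For each $c\in\mathcal C$, let $g_c$ be a vector in the domain of $D_c$ with $\|D_cg_c\|\le1$. Then for every $f$,
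$$
\sum_{c\in\mathcal C}|\la f,g_c\ra|^2\le\fw_\lambda[\alpha,\beta)(f).
$$
\end{proposition}

\begin{proof}
Put $g_c^{(j)}=R_{c|j}\cdots R_{c|1}g_c$. We claim that for every chain $d$ of length $j$ with $1\le j\le N$, and every $f$,
\begin{equation}\label{eq.induction}
\sum_{c\in\mathcal C,\ c|j=d}|\la f,g^{(j)}_c\ra|^2\le\fr_d(f).
\end{equation}
For $j=N$ there is at most one term, and it is at most $\|f\|^2\le\fr_d(f)$.

Suppose that the claim holds for $j+1$, and let $d'=(d,\ep)$ be a chain. Applying the claim to the vector $R_{d'}^{-1}f$ gives
$$
\sum_{c|j+1=d'}|\la f,g_c^{(j)}\ra|^2
=\sum_{c|j+1=d'}|\la R_{d'}^{-1}f,g_c^{(j+1)}\ra|^2
\le\fr_{d'}(R_{d'}^{-1}f)=\la R_{d'}^{-1}f,f\ra .
$$
Sum over $\ep$. By Proposition \ref{prop.mcshane} the result is at most $\fw_d^+(f)\le\fr_d(f)$, which proves \eqref{eq.induction}. The same step for $j=0$, with $\ep\in[\alpha,\beta)$, proves the proposition.
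\end{proof}

\subsection{The main estimate, and surfaces with boundary}

\begin{theorem}\label{thm.l2}
Let $\fS$ be a triangulable pb surface, and let $\chi$ be any central character. Then $\sum_{\varphi\in\Gamma}|\la f,U_\varphi g\ra|^2<\infty$ for all $f,g$ in a dense subspace of $\cH_\chi$.
\end{theorem}

If $\fS$ is a polygon then $\Gamma$ is trivial, so we exclude this case. We choose a chain $c=(\ep_1,\dots,\ep_N)$ whose arcs cut $\fS$ into a polygon, as follows. On a pb surface that is not a polygon, there is a non-separating arc starting at any given boundary puncture, and at any given puncture if there is no boundary. It goes to another boundary circle, to another interior puncture, or around a handle. Let $\gamma_1$ be such an arc from $m$. After cutting along $\gamma_1,\dots,\gamma_j$, the sector between $\ep_j$ and $\eta_j$ is a boundary puncture of a connected surface, and we let $\gamma_{j+1}$ be such an arc from it. Each cut raises the Euler characteristic, so we reach a polygon.

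By the Alexander lemma, an element of $\Gamma$ that fixes all the oriented arcs $\gamma_j$ is trivial. Hence distinct elements of $\Gamma$ send $c$ to distinct chains.

Fix a triangulation $\lambda_0$ containing the arcs of $c$. We realize the Weyl system of $\lambda_0$ on $L^2(\bR^d)$, and prove Theorem \ref{thm.l2} for the subspace $\cG$. On $\cG$, each $R_{c|j}$ acts as a finite sum of operators $e^{x(b)}$. So $\cG$ lies in the domain of $D_c$, and the forms $\fw_{\lambda_0}[\alpha,\beta)$ are finite on it.

\begin{proof}[Proof of Theorem \ref{thm.l2} when $\partial\fS\ne\emptyset$]
Here $\wt\Lambda_\lambda=\Lambda_\lambda$, and we work on $\cH_\chi$ itself. By \eqref{eq.U} and Lemma \ref{lem.chain}, we have $U_\varphi D_cU_\varphi^{-1}=D_{\varphi c}$. Thus $\|D_{\varphi c}U_\varphi g\|=\|D_cg\|$ for all $\varphi$. Let $\alpha$ and $\beta$ be the first and last ends. Proposition \ref{prop.bessel}, applied to the chains $\varphi c$ and the vectors $U_\varphi g$, gives
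$$
\sum_{\varphi\in\Gamma}|\la f,U_\varphi g\ra|^2\le\fw_{\lambda_0}[\alpha,\beta)(f)\cdot\|D_cg\|^2<\infty
\qquad(f,g\in\cG).\qedhere
$$
\end{proof}

\subsection{Surfaces without boundary}\label{subsec.closed}

Now let $\partial\fS=\emptyset$. The vector $L=a_{\tau\ep}-a_\ep$ is the sum of the $e_v$ along the closed path of level $1$ around $m$. It lies in $Z$, since \eqref{eq.rhombus} is periodic. We have
$$
\la L,a_\ep\ra=2 .
$$
For $n\ge3$ this is immediate from \eqref{eq.rhombus}. For $n=2$, let $\iota,\iota'\in\{0,1\}$ record whether the other two corners of the triangle are at $m$. Then the pairing is $(1+\iota)+(1+\iota')-(\iota+\iota')=2$. So the corner vectors cannot act on $\cH_\chi$, and we must vary the central character.

Let $x$ be the given Weyl system on $\Lambda_{\lambda_0}$. For $\theta\in\bR$ put
$$
x_\theta(b)=x(b)+\theta\rho(b),\qquad \rho=\la\,\cdot\,,a_{\ep_1}\ra .
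$$
This is an irreducible system on the same space $\cH_\chi$. Let $U_\varphi(\theta)$ be its mapping class operators, so that $U_\varphi(0)=U_\varphi$.

\begin{lemma}\label{lem.continuity}
For fixed $\varphi$, $f$ and $g$, the number $|\la f,U_\varphi(\theta)g\ra|$ is continuous in $\theta$.
\end{lemma}

\begin{proof}
Choose flips from $\lambda_0$ to $\varphi\lambda_0$. By \eqref{eq.mut}, conjugation by $U_\varphi(\theta)$ sends $x_\theta(b)$ to $K(\theta)x_\theta(Ab)K(\theta)^{-1}$. Here $K(\theta)$ is a finite product of operators $\Phi(x_\theta(b'))$, so it is strongly continuous. The map $A$ is a form-preserving automorphism of $\Lambda_{\lambda_0}$ that is the identity on $Z$.

Let $M$ be a unitary that conjugates $x(b)$ to $x(Ab)$ for all $b$. Since $\rho\circ A-\rho$ vanishes on $Z$, there is a vector $y$ such that $e^{\ri\theta x(y)}M$ conjugates $x_\theta(b)$ to $x_\theta(Ab)$ for all $b$ and $\theta$. Hence $U_\varphi(\theta)$ equals $K(\theta)e^{\ri\theta x(y)}M$ up to a phase.
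\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.l2} when $\partial\fS=\emptyset$]
On $\wt\cH=L^2(\bR,d\theta)\otimes\cH_\chi$, define a Weyl system on $\wt\Lambda_{\lambda_0}$ by
$$
\wt x(b)=x(b)+\theta\rho(b)\quad(b\in\Lambda_{\lambda_0}),\qquad
\wt x(a_{\ep_1})=-2\pi\ri\hbar\,\partial_\theta .
$$
It is irreducible, because $\wt x(L)=\chi(L)+2\theta$. We apply Proposition \ref{prop.bessel} to this system.

For each $\varphi\in\Gamma$, choose the lift $\wt\varphi$ of its action on the ends for which $\ep_1\le\wt\varphi\ep_1<\tau\ep_1$. Then $\tau^{-1}\ep_1<\wt\varphi^{-1}\ep_1\le\ep_1$. So both $\wt\varphi\ep_1$ and $\wt\varphi^{-1}\ep_1$ lie in $[\tau^{-1}\ep_1,\tau\ep_1)$. Put
$$
\fw=\fw_{\lambda_0}[\tau^{-1}\ep_1,\tau\ep_1).
$$

The lift gives a form-preserving isomorphism $\wt\Lambda_{\lambda_0}\to\wt\Lambda_{\varphi\lambda_0}$, sending $e_v$ to $e_{\varphi v}$ and $a_\ep$ to $a_{\wt\varphi\ep}$. The radical of $\wt\Lambda_{\lambda_0}$ is contained in $Z$, on which $\varphi$ acts trivially. So the Stone--von Neumann theorem provides a unitary $\wt U_\varphi$ implementing this isomorphism. By Lemma \ref{lem.corner}, it does the same for every triangulation. Therefore
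\begin{equation}\label{eq.both}
\wt U_\varphi D_c\wt U_\varphi^{-1}=D_{\wt\varphi c},\qquad
\wt U_\varphi^{-1}D_c\wt U_\varphi=D_{\wt\varphi^{-1}c}.
\end{equation}
The operator $\wt U_\varphi$ commutes with $\wt x(L)$, and hence with $\theta$. So it is a direct integral of unitaries $\wt U_\varphi(\theta)$. For almost every $\theta$, the operator $\wt U_\varphi(\theta)$ equals $U_\varphi(\theta)$ up to a phase.

Let $f,g\in\cG$, and put $F=e^{-\theta^2}\otimes f$ and $G=e^{-\theta^2}\otimes g$. These lie in the domain of $D_c$, and $\fw$ is finite on them. Define
$$
h_\varphi(\theta)=e^{-2\theta^2}\la f,\wt U_\varphi(\theta)g\ra .
$$
Its Fourier transform can be written in two ways:
$$
\hat h_\varphi(\xi)=\int e^{\ri\xi\theta}h_\varphi(\theta)\,d\theta
=\la e^{\ri\xi\theta}F,\wt U_\varphi G\ra
=\overline{\la e^{-\ri\xi\theta}G,\wt U_\varphi^{-1}F\ra}.
$$
Conjugation by $e^{\ri\xi\theta}$ shifts every $\wt x(a_\ep)$ by $2\pi\hbar\xi$. Hence $\fw(e^{\ri\xi\theta}F)=e^{2\pi\hbar\xi}\fw(F)$, and likewise for $G$.

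Apply Proposition \ref{prop.bessel} first to the chains $\wt\varphi c$ with the vectors $\wt U_\varphi G$, and then to the chains $\wt\varphi^{-1}c$ with the vectors $\wt U_\varphi^{-1}F$. By \eqref{eq.both} we obtain
\begin{align*}
\sum_{\varphi}|\hat h_\varphi(\xi)|^2&\le e^{2\pi\hbar\xi}\,\fw(F)\,\|D_cG\|^2,\\
\sum_{\varphi}|\hat h_\varphi(\xi)|^2&\le e^{-2\pi\hbar\xi}\,\fw(G)\,\|D_cF\|^2 .
\end{align*}
So $\sum_\varphi|\hat h_\varphi(\xi)|^2\le Ce^{-2\pi\hbar|\xi|}$ for a constant $C$. Fourier inversion and the Cauchy--Schwarz inequality now give
$$
\sum_\varphi\|h_\varphi\|_{L^\infty}^2
\le\sum_\varphi\|\hat h_\varphi\|_{L^1}^2
\le\pi\int(1+\xi^2)\sum_\varphi|\hat h_\varphi(\xi)|^2\,d\xi<\infty .
$$
By Lemma \ref{lem.continuity}, $|h_\varphi|$ agrees almost everywhere with a continuous function whose value at $0$ is $|\la f,U_\varphi g\ra|$. Thus $|\la f,U_\varphi g\ra|\le\|h_\varphi\|_{L^\infty}$, and the theorem follows.
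\end{proof}

\subsection{The structure of the representations}\label{subsec.structure}

The remaining parts of Theorem \ref{thm.main} follow from Theorem \ref{thm.l2} by standard arguments. Parts (2) and (3) are proved for every triangulable pb surface. Let $\mathcal L(\Gamma,\kappa)$ be the von Neumann algebra generated by the twisted regular representation. It is finite, with the faithful trace given by the vector $\delta_1$.

\begin{proof}[Proof of Theorem \ref{thm.main}]
Part (1) is Theorem \ref{thm.l2}.

(2) For $g\in\cG$, define
$$
T_gf=\sum_{\psi\in\Gamma}\la f,U_\psi g\ra\,\delta_\psi
$$
on the set of all $f$ for which this vector lies in $\ell^2(\Gamma,\kappa)$. The operator $T_g$ is closed and commutes with the action of $\Gamma$. It is densely defined by (1). So the partial isometry $V_g$ in its polar decomposition is a bounded intertwiner, and its kernel is orthogonal to $g$.

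Choose $g_1,g_2,\ldots\in\cG$ with dense span. Then $\bigoplus_j2^{-j}V_{g_j}$ is a bounded injective intertwiner from $\cH_\chi$ to $\ell^2(\Gamma,\kappa)^{\oplus\infty}$. Its polar part is an isometric embedding. The other assertions of (2) hold for $\ell^2(\Gamma,\kappa)$, and they pass to multiples and to subrepresentations.

(3) By (2), $\cH_\chi$ is a normal module over $\mathcal L(\Gamma,\kappa)$. Suppose that $\mathscr K\subset\cH_\chi$ is an irreducible subrepresentation. Then the algebra of all bounded operators on $\mathscr K$ is a direct summand of the finite algebra $\mathcal L(\Gamma,\kappa)$, so $\dim\mathscr K<\infty$. For an orthonormal basis $(f_i)$ of $\mathscr K$, we have $\sum_{i,j}|\la f_i,U_\varphi f_j\ra|^2=\dim\mathscr K$ for every $\varphi$. If $\Gamma$ is infinite, this contradicts the vanishing of the matrix coefficients at infinity.

(4) An element of $\Gamma$ with finite conjugacy class commutes with a nonzero power of every Dehn twist. So it fixes every isotopy class of simple closed curves. On a punctured surface of genus at least two it is therefore trivial \cite[Chapter 3]{FM12}. It follows that $\mathcal L(\Gamma,\kappa)$ is a factor of type ${\rm II}_1$. A nonzero separable normal module over such a factor is faithful, and it is classified by its dimension in $(0,\infty]$; see \cite[Chapter 3]{GHJ89}. This proves the first assertion.

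Since the dimension of $\cH_\chi$ is positive, some finite multiple $\cH_\chi^{\oplus k}$ contains $\ell^2(\Gamma,\kappa)$. The Hilbert space $\cH_\chi$ is infinite-dimensional, so Fell's absorption principle gives
$$
\ell^2(\Gamma,\kappa)\otimes\overline{\cH_\chi}\cong\ell^2(\Gamma)^{\oplus\infty}.
$$
Together with (2), this shows that $\cH_\chi\otimes\overline{\cH_\chi}$ is a normal module over the untwisted group factor, and that its $k$-th multiple has infinite dimension. So it has infinite dimension itself, and it is isomorphic to $\ell^2(\Gamma)^{\oplus\infty}$.
\end{proof}

\begin{thebibliography}{CEMR24}

\bibitem[Bow96]{Bow96} B.~H. Bowditch, {\it A proof of McShane's identity via Markoff triples}, Bull. London Math. Soc. {\bf 28} (1996).

\bibitem[CF99]{CF99} L.~O. Chekhov and V.~V. Fock, {\it A quantum Teichm\"uller space}, Theoret. and Math. Phys. {\bf 120} (1999).

\bibitem[CEMR24]{CEMR24} S. Collier, L. Eberhardt, B. M\"uhlmann and V.~A. Rodriguez, {\it The Virasoro minimal string}, SciPost Phys. {\bf 16} (2024).

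\bibitem[FM12]{FM12} B. Farb and D. Margalit, {\it A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FG06]{FG06} V.~V. Fock and A.~B. Goncharov, {\it Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES {\bf 103} (2006).

\bibitem[FG09a]{FG09a} V.~V. Fock and A.~B. Goncharov, {\it Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009).

\bibitem[FG09b]{FG09b} V.~V. Fock and A.~B. Goncharov, {\it The quantum dilogarithm and representations of quantum cluster varieties}, Invent. Math. {\bf 175} (2009).

\bibitem[FST08]{FST08} S. Fomin, M. Shapiro and D. Thurston, {\it Cluster algebras and triangulated surfaces. Part I: Cluster complexes}, Acta Math. {\bf 201} (2008).

\bibitem[FK14]{FK14} L. Funar and R.~M. Kashaev, {\it Centrally extended mapping class groups from quantum Teichm\"uller theory}, Adv. Math. {\bf 252} (2014).

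\bibitem[GS15]{GS15} A.~B. Goncharov and L. Shen, {\it Geometry of canonical bases and mirror symmetry}, Invent. Math. {\bf 202} (2015).

\bibitem[GS19]{GS19} A.~B. Goncharov and L. Shen, {\it Quantum geometry of moduli spaces of local systems and representation theory}, arXiv:1904.10491.

\bibitem[GSun24]{GSun24} A.~B. Goncharov and Z. Sun, {\it Exponential volumes of moduli spaces of hyperbolic surfaces}, preprint, 2024.

\bibitem[GHJ89]{GHJ89} F.~M. Goodman, P. de la Harpe and V.~F.~R. Jones, {\it Coxeter graphs and towers of algebras}, Springer, 1989.

\bibitem[Hat91]{Hat91} A. Hatcher, {\it On triangulations of surfaces}, Topology Appl. {\bf 40} (1991).

\bibitem[HS23]{HS23} Y. Huang and Z. Sun, {\it McShane identities for higher Teichm\"uller theory and the Goncharov--Shen potential}, Mem. Amer. Math. Soc. {\bf 286} (2023).

\bibitem[Kas98]{Kas98} R.~M. Kashaev, {\it Quantization of Teichm\"uller spaces and the quantum dilogarithm}, Lett. Math. Phys. {\bf 43} (1998).

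\bibitem[Kas01]{Kas01} R.~M. Kashaev, {\it On the spectrum of Dehn twists in quantum Teichm\"uller theory}, in Physics and combinatorics (Nagoya, 2000), World Scientific, 2001.

\bibitem[KN11]{KN11} R.~M. Kashaev and T. Nakanishi, {\it Classical and quantum dilogarithm identities}, SIGMA {\bf 7} (2011).

\bibitem[Kim21]{Kim21} H.~K. Kim, {\it Irreducible self-adjoint representations of quantum Teichm\"uller space and the phase constants}, J. Geom. Phys. {\bf 162} (2021).

\bibitem[KW24]{KW24} H.~K. Kim and Z. Wang, {\it Naturality of ${\rm SL}_n$ quantum trace maps for surfaces}, arXiv:2412.16959.

\bibitem[Lab08]{Lab08} F. Labourie, {\it Cross ratios, Anosov representations and the energy functional on Teichm\"uller space}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 41} (2008).

\bibitem[LY23]{LY23} T.~T.~Q. L\^e and T. Yu, {\it Quantum traces for $SL_n$-skein algebras}, arXiv:2303.08082.

\bibitem[McS98]{McS98} G. McShane, {\it Simple geodesics and a series constant over Teichm\"uller space}, Invent. Math. {\bf 132} (1998).

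\bibitem[Mos88]{Mos88} L. Mosher, {\it Tiling the projective foliation space of a punctured surface}, Trans. Amer. Math. Soc. {\bf 306} (1988).

\bibitem[SS17]{SS17} G. Schrader and A. Shapiro, {\it Continuous tensor categories from quantum groups I: algebraic aspects}, arXiv:1708.08107.

\bibitem[SS18]{SS18} G. Schrader and A. Shapiro, {\it On $b$-Whittaker functions}, arXiv:1806.00747.

\bibitem[Tes07]{Tes07} J. Teschner, {\it An analog of a modular functor from quantized Teichm\"uller theory}, in Handbook of Teichm\"uller theory, Vol. I, European Mathematical Society, 2007.

\bibitem[Ver90]{Ver90} H. Verlinde, {\it Conformal field theory, two-dimensional quantum gravity and quantization of Teichm\"uller space}, Nuclear Phys. B {\bf 337} (1990).

\bibitem[Wor00]{Wor00} S.~L. Woronowicz, {\it Quantum exponential function}, Rev. Math. Phys. {\bf 12} (2000).

\end{thebibliography}

\end{document}
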